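\documentclass[12pt,leqno]{amsart}
\usepackage{amssymb}

\theoremstyle{plain}
\newtheorem{thm}{Theorem}
\newtheorem{prop}{Proposition}
\newtheorem*{lemma}{Lemma}
\newtheorem*{cor}{Corollary}
\theoremstyle{definition}
\newtheorem{defn}{Definition}
\newtheorem{exmp}{Example}
\newtheorem*{rem}{Remark}

\newcommand{\R}{\mathbb R}
\newcommand{\C}{\mathbb C}
\newcommand{\ImH}{\operatorname{Im}\mathbb H}
\newcommand{\Sp}{\mathsf{Sp}}
\newcommand{\cS}{\mathcal S}
\newcommand{\cL}{\mathcal L}
\newcommand{\cM}{\mathcal M}
\newcommand{\cU}{\mathcal U}
\newcommand{\cF}{\mathcal F}
\newcommand{\hS}{\widehat\Sigma}
\newcommand{\tV}{\widetilde V}
\newcommand{\Scal}{\operatorname{Scal}}

\begin{document}

\noindent{\large\bf Spinor bundles on surfaces, zeros of eigenspinors, and flat handlebodies}

\bigskip
\begin{center}
Claude\\
Autonomous unpublished manuscript
\end{center}

\noindent{\small{\bf Abstract.}
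It is shown that every Riemannian metric on the 2-sphere is a constant multiple of $H^2g$, where $g$ and $H>0$ are the induced metric and the mean curvature of the boundary of a ball immersed in $\R^3$. This ball is unique up to similarity. The same holds for metrics on the torus and flat solid tori. For a handlebody of any genus the flat structure is unique, and the metrics that occur on the boundary form a union of components of an open set defined by the absence of twisted harmonic spinors. The main tool is an analogue of Courant's nodal theorem, valid for every bundle of Clifford modules on a closed surface: an eigenspinor with eigenvalue $\lambda\neq0$ has at most $N+b_1/2$ zeros, where $N$ is the number of eigenvalues of modulus less than $|\lambda|$ and $b_1$ is the first Betti number. This gives topological bounds for the multiplicities of Dirac eigenvalues. In particular, for every metric on the sphere the first eigenvalue is simple over the quaternions.

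\medskip
\noindent{\bf Keywords:} spinor bundles, Dirac operator, Weierstrass representation, mean curvature, flat 3-manifolds

\medskip
\noindent{\bf Mathematics Subject Classification (2020):} Primary 53C27 and 53C42; Secondary 58J50 and 53A05.}

\section{Introduction}

\noindent A surface can be given a spinor bundle either from within or from without. From within, one prescribes a bundle of irreducible modules over the Clifford bundle; Friedrich and Trautman \cite{FT} showed that these are the bundles associated with Lipschitz structures. From without, one immerses the surface in Euclidean space and restricts the constant spinors \cite{Tr,FT}. The second construction yields more than a bundle. If $g$ is the induced metric and the mean curvature $H$ is positive, then the constant spinors become eigenspinors of the Dirac operator of the metric $H^2g$. They have eigenvalue $1$ and no zeros. This paper is about the passage in the opposite direction: which intrinsic Dirac operators come from surfaces in flat space?

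\smallskip

Recall that, by the spinor form of the Weierstrass representation \cite{Fr,KPP,Ta}, an eigenspinor of a metric $\gamma$ defines locally a conformal map into $\R^3$ for which $H^2g$ is a constant multiple of $\gamma$. To prescribe $H^2g$ is to prescribe the conformal structure and the mean curvature half-density, a problem studied in \cite{KPP,Ka}. There are three difficulties. The map has branch points at the zeros of the spinor, it may have periods, and the representation says little about its global shape. Branch points are also allowed in Anderson's solution of the related problem in which the conformal structure and the function $H$ are prescribed \cite{An}. A necessary condition concerning the shape was found by Hijazi and Montiel \cite{HM}, building on \cite{HMZ}: if the surface bounds a compact flat manifold, then $1$ is the \emph{smallest} positive eigenvalue of $H^2g$.

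On the sphere we prove the converse and solve the problem completely. \emph{For every Riemannian metric $\gamma$ on $S^2$ there is a ball immersed in $\R^3$, unique up to similarity, on whose boundary}
\[
H>0\qquad\text{and}\qquad H^2g=\lambda_1(\gamma)^2\,\gamma .
\]
Here $\lambda_1(\gamma)$ is the first positive Dirac eigenvalue. This may be compared with Weyl's problem \cite{Ni}, in which $g$ itself is prescribed and has to have positive curvature; here there is no condition on the metric. It follows that the inequality of Hijazi and Montiel is sharp for every metric on the sphere. It also follows that the space of mean convex spheres bounding immersed balls is contractible modulo similarities.

The theorem extends to higher genus, with flat handlebodies in place of balls. The rotational part of the holonomy is then found by minimizing the first eigenvalue over flat $\Sp(1)$-bundles. We obtain uniqueness in every genus, and existence for all metrics on the torus. In general, existence depends only on the conformal class, and it can be lost under deformation only when a twisted harmonic spinor appears.

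\smallskip

Branch points are excluded by a theorem of independent interest. For the Laplacian, Courant's theorem controls the nodal set of an eigenfunction by the position of its eigenvalue in the spectrum, and Cheng \cite{Ch} deduced topological bounds for multiplicities on surfaces. For the Dirac operator, the known bounds for zeros and multiplicities \cite{FLPP,Am} involve the product of $\lambda^2$ and the area. This product is unbounded in every conformal class, even for the first eigenvalue \cite{AJ}. We give bounds that depend only on the topology and on the number of smaller eigenvalues. They hold for arbitrary connections, and the surface need not be orientable. They show that the free choice of multiplicities conjectured by Dahl \cite{Da} is not available in dimension two.

The bounds are proved in Section~\ref{s:zeros}. In Section~\ref{s:hand} we study the lowest twisted eigenspinors on the boundary of a handlebody, and in Section~\ref{s:fill} we use them to construct flat metrics by the continuity method. The dependence on the genus is discussed in Section~\ref{s:top}.

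\section{Notation and preliminaries}\label{s:not}

\noindent Manifolds and maps are smooth. Throughout, $\Sigma$ is a closed connected surface with a Riemannian metric $\gamma$, and $b_1$ is its first Betti number. Vectors and 1-forms are identified by the metric, and Clifford multiplication satisfies $X\cdot X\cdot\psi=-|X|^2\psi$.

A \emph{Dirac bundle} is a Euclidean or Hermitian bundle of Clifford modules with a metric connection, such that Clifford multiplication is skew and parallel. A \emph{spinor bundle} on $\Sigma$ is a complex Dirac bundle of rank $2$. Thus every Lipschitz structure in the sense of \cite{FT}, with any compatible unitary connection, gives a spinor bundle. The Dirac operator $D$ is self-adjoint, its domain is the Sobolev space $L^2_1$, and its spectrum is discrete. For a complex Dirac bundle, $N(\lambda)$ denotes the number of eigenvalues of modulus less than $|\lambda|$, counted with complex multiplicity. If $D'$ is the Dirac operator of the metric $u^2\gamma$, then \cite{Hi}
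\begin{equation}\label{e:conf}
D'(u^{-1/2}\psi)=u^{-3/2}D\psi .
\end{equation}

Choose a local orientation and an oriented orthonormal frame $(e_1,e_2)$, and put $j=e_2e_1$. This element of the Clifford bundle is parallel, anticommutes with vectors, and satisfies
\[
j^2=-1,\qquad e_1j=e_2,\qquad e_2j=-e_1 .
\]
Hence $D=e_1\cdot(\nabla_1+j\nabla_2)$. We let a complex function $h=h'+ih''$, with $h'$ and $h''$ real, act on spinors by
\[
h*\psi=(h'+h''j)\cdot\psi .
\]
Then $|h*\psi|=|h|\,|\psi|$ and
\begin{equation}\label{e:leib}
D(h*\psi)=\bar h*D\psi+e_1\cdot\bigl((\partial_1h+i\partial_2h)*\psi\bigr).
\end{equation}
The last term vanishes if $h$ is holomorphic.

By unique continuation \cite{Ar}, an eigenspinor $\psi\neq0$ vanishes to finite order at every point. Its leading Taylor term satisfies the Cauchy--Riemann equation. Therefore, in a holomorphic coordinate $z$ centred at the point,
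\begin{equation}\label{e:order}
\psi=z^m*\psi_0+O(|z|^{m+1}),\qquad \psi_0\neq0 .
\end{equation}
The zeros are thus isolated. Counted with the orders $m$, they form the \emph{divisor} $Z$ of $\psi$.

We shall use the following removability statement. Let $w$ be a bounded spinor field that is smooth outside a finite set, and suppose that $Dw$ is bounded there. Then $w\in L^2_1$. Indeed, cutting off in discs of radius $\varepsilon$ produces an error of size $O(\varepsilon)$ in $L^1$. So $Dw\in L^2$ in the sense of distributions, and elliptic regularity applies.

\section{Zeros of eigenspinors}\label{s:zeros}

\begin{defn}
For an effective divisor $Z$ on $\Sigma$, let $\cL(Z)$ be the real vector space of sections $h'+h''j$ of the even Clifford bundle, defined outside the support of $Z$, such that $h'+ih''$ is locally meromorphic with poles bounded by $Z$.
\end{defn}

If $\Sigma$ is oriented, this is the usual Riemann--Roch space. Otherwise, it is a real form of the Riemann--Roch space of the lifted divisor on the orientation cover. In both cases the Riemann--Roch theorem gives $\dim_\R\cL(Z)\ge2\deg Z+\chi(\Sigma)$. The subspace $\cL(0)$ consists of the parallel sections. Its dimension is $2$ in the first case and $1$ in the second, that is, $\chi(\Sigma)+b_1$. Hence
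\begin{equation}\label{e:RR}
\dim_\R\cL(Z)/\cL(0)\ge 2\deg Z-b_1 .
\end{equation}

\begin{thm}\label{t:zeros}
Let $\psi$ be an eigenspinor of a complex Dirac bundle on $\Sigma$, with eigenvalue $\lambda\neq0$ and divisor $Z$. Then
\[
\dim_\R\cL(Z)/\cL(0)\le 2N(\lambda)\qquad\text{and}\qquad
\deg Z\le N(\lambda)+\tfrac12 b_1 .
\]
\end{thm}

\begin{proof}
For $h\in\cL(Z)$ put $w=h*\psi$. By \eqref{e:order}, $w$ is bounded. By \eqref{e:leib}, outside the zeros of $\psi$,
\[
Dw=\lambda\,\bar h*\psi,\qquad\text{so that}\qquad |Dw|=|\lambda|\,|w| .
\]
Therefore $w\in L^2_1$ and $\|Dw\|=|\lambda|\,\|w\|$.

Let $P$ be the orthogonal projection onto the sum of the eigenspaces with eigenvalues of modulus less than $|\lambda|$. Its image has real dimension $2N(\lambda)$. Suppose that $Pw=0$. Expanding $w$ in eigenspinors, we see that the equality of norms forces $D^2w=\lambda^2w$. On the other hand, \eqref{e:leib} applied to $\bar h$ gives
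\[
D^2w=\lambda^2w+\lambda\,e_1\cdot\bigl((\partial_1\bar h+i\partial_2\bar h)*\psi\bigr).
\]
So $\bar h$, as well as $h$, is holomorphic where $\psi\neq0$, and $h\in\cL(0)$. The kernel of the real linear map $h\mapsto P(h*\psi)$ is thus contained in $\cL(0)$. This proves the first inequality, and the second follows from \eqref{e:RR}.
\end{proof}

\begin{thm}\label{t:mult}
Let $\lambda\neq0$ be an eigenvalue of the Dirac operator of a spinor bundle on $\Sigma$, of complex multiplicity $m$.

\noindent{\rm(i)} One has $m\le 2N(\lambda)+b_1+2$.

\noindent{\rm(ii)} If $N(\lambda)=0$ and $\Sigma$ is oriented and carries a non-constant meromorphic function of degree $d$, then $m\le2d$.

\noindent{\rm(iii)} For every metric on $S^2$, the first positive eigenvalue of the spin Dirac operator has complex multiplicity $2$, and its eigenspinors have no zeros.
\end{thm}

\begin{proof}
By \eqref{e:order}, raising the order of vanishing at a point by one imposes two complex linear conditions on an eigenspinor. If $m>2d$, there is therefore an eigenspinor vanishing on any given effective divisor of degree $d$. This contradicts Theorem~\ref{t:zeros} if $d$ is the least integer greater than $N(\lambda)+\frac12b_1$, which gives (i). For (ii), use the polar divisor of the function. In (iii) the spectrum is symmetric and there are no harmonic spinors \cite{Hi}, so $N(\lambda)=b_1=0$. The multiplicity is even because the eigenspaces are quaternionic.
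\end{proof}

\begin{rem}
For a spin structure on a surface of genus $p$, the harmonic spinors have complex dimension at most $p+1$ \cite{Hi}. Let the positive eigenvalues be listed with quaternionic multiplicity. The $k$-th one then has $N\le4(k-1)+p+1$, so its quaternionic multiplicity is at most $4k+2p-2$, for every metric.
\end{rem}

\begin{exmp}
Twist the spin bundle of the round sphere by a line bundle of degree $d\ge0$ with constant curvature. The harmonic spinors have dimension $d$, so $N(\lambda)=d$ for the first positive eigenvalue. Its eigenspinors are $\varphi+\lambda^{-1}D\varphi$, where $\varphi$ is a holomorphic section of the half-spinor bundle of degree $d+1$. If $\varphi$ has a zero of order $d+1$, the eigenspinor has a zero of order $d$. Thus Theorem~\ref{t:zeros} is sharp on the sphere for every value of $N$. On the square torus with the spin structure that is antiperiodic in both directions, the first positive eigenvalue has $m=4$, so equality holds in Theorem~\ref{t:mult}(i) and (ii).
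\end{exmp}

\section{Spinors on the boundary of a handlebody}\label{s:hand}

\subsection{Ground states}

Let $V$ be an oriented three-dimensional handlebody of genus $p\ge0$ with a fixed spin structure; for $p=0$ it is a ball. From now on $\Sigma=\partial V$, with the induced spin structure. The group $\Gamma=\pi_1(V)$ is free of rank $p$. We write $\tV$ for the universal cover and $\hS$ for its boundary, which is connected.

Choose disjoint discs that cut $V$ into a ball; their boundaries $m_1,\dots,m_p$ are the \emph{meridians}. Choose disjoint collars of these discs. On the $l$-th collar take a function that passes from $0$ to $1$ and is constant near both ends. Its differential, extended by zero, is a closed 1-form $\alpha_l$ on $V$. The surface $\hS$ is a union of planar surfaces glued in the pattern of a tree, so its first homology is generated by the lifts of the meridians.

The spin bundle $S$ of $(\Sigma,\gamma)$ is a right quaternionic line bundle. In a local spin frame it is $\mathbb H$, and vectors act by left multiplication by imaginary quaternions. It carries the quaternionic product $(\varphi,\psi)=\bar\varphi\psi$.

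For a homomorphism $\rho:\Gamma\to\Sp(1)$, a \emph{$\rho$-spinor} is a spinor field on $\hS$ with
\[
\psi(ax)=\psi(x)\rho(a)^{-1},\qquad a\in\Gamma .
\]
The $\rho$-spinors are the sections of a real Dirac bundle $S_\rho$ of rank $4$ on $\Sigma$. Its complexification is $S\otimes_\C E_\rho$, where $E_\rho$ is the flat Hermitian bundle of rank $2$ on $V$ defined by $\rho$. Since $j$ anticommutes with $D$, all the spectra below are symmetric.

\begin{defn}
For a flat Hermitian bundle $W$ on $V$, let $\lambda(\gamma,W)\ge0$ be the least modulus of an eigenvalue of $D$ on $S\otimes W$. Put
\[
\mu(\gamma)=\min_\rho\lambda(\gamma,E_\rho).
\]
A \emph{ground state} of $\gamma$ is a pair $(\rho,\psi)$, where $\psi\neq0$ is a $\rho$-spinor with $D\psi=\mu(\gamma)\psi$.
\end{defn}

The bundles $S$ of different metrics are identified as in \cite{BG}, and the $E_\rho$ form a smooth family over the compact manifold $\Sp(1)^p$. So ground states exist, and continuity of eigenvalues and elliptic regularity give the following.

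\smallskip
\noindent(C)\; \emph{If $\gamma_i\to\gamma$ smoothly, then $\lambda(\gamma_i,W)\to\lambda(\gamma,W)$ for every $W$, and $\mu(\gamma_i)\to\mu(\gamma)$. Every sequence of ground states of the $\gamma_i$ with unit $L^2$-norm has a subsequence that converges, smoothly on compact subsets of $\hS$, to a ground state of $\gamma$.}

\subsection{Periods and branch points}

To a $\rho$-spinor $\psi$ one associates the 1-form on $\hS$, with values in $\ImH=\R^3$,
\[
\xi_\psi(X)=(\psi,X\cdot j\cdot\psi).
\]
It is unchanged under the substitution \eqref{e:conf}, and $a^*\xi_\psi=\rho(a)\,\xi_\psi\,\rho(a)^{-1}$. The local part of the next proposition is the Weierstrass representation \cite{Fr,KPP}. For tori, a relation between periods and variations of the multipliers is familiar from the theory of spectral curves \cite{Ta}.

\begin{prop}\label{p:weier}
Let $\mu=\mu(\gamma)>0$ and let $(\rho,\psi)$ be a ground state. Then $\xi_\psi=df$ for a map $f:\hS\to\R^3$ that is equivariant with respect to a homomorphism from $\Gamma$ to the group of Euclidean motions. Where $\psi\neq0$, the map $f$ is an immersion, with induced metric $g=|\psi|^4\gamma$ and with $H^2g=\mu^2\gamma$.
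\end{prop}

\begin{proof}
Write $\xi=\xi_\psi$. In a spin frame $\xi(X)=\bar\psi\,(Xj)\,\psi$, so $\xi$ is $|\psi|^2$ times an isometric map. Since Clifford multiplication is skew,
\[
d\xi(e_1,e_2)=(D\psi,\psi)-(\psi,D\psi)=0,\qquad
\sum_k(\nabla_k\xi)(e_k)=-2\mu\,(\psi,j\cdot\psi).
\]
Thus a local primitive $f$ has $g=|\psi|^4\gamma$ and $|\Delta_gf|=2\mu|\psi|^{-2}$. This gives $|H|=\mu|\psi|^{-2}$.

It remains to show that the periods vanish. Trivialize $E_\rho$ over the $l$-th collar by choosing a lift of the collar to $\tV$. For $v\in\ImH$ and real $t$, add to the connection the term $t\alpha_l$ times right multiplication by $v$. The result is again a flat $\Sp(1)$-connection on $V$. Its Dirac operator is $D_t\psi=D\psi+t\,\alpha_l\cdot\psi v$. By the definition of $\mu$, one has $\|D_t\psi\|\ge\mu\|\psi\|$, with equality at $t=0$. Differentiating at $t=0$ gives
\[
\mu\int_\Sigma\operatorname{Re}\bigl((\psi,\alpha_l\cdot\psi)\,v\bigr)=0
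\qquad\text{for all }v\in\ImH .
\]
Now $(\psi,\alpha_l\cdot\psi)=-(\alpha_l\wedge\xi)(e_1,e_2)$ is imaginary. Hence $\int\alpha_l\wedge\xi=0$, which says that $\xi$ has zero period over a lift of $m_l$. By equivariance this holds for all the lifts. So $\xi=df$ on $\hS$, and $f(ax)-\rho(a)f(x)\rho(a)^{-1}$ is independent of $x$.
\end{proof}

For $p=0$, ground states have no zeros by Theorem~\ref{t:mult}. For $p>1$, and already for $p=1$, there is no meromorphic function with a single simple pole. We use an abelian integral instead and absorb its periods in a flat bundle.

\begin{prop}\label{p:nozero}
Let $\mu=\mu(\gamma)>0$, and assume that $\lambda(\gamma,W)\ge\mu$ for every flat Hermitian bundle $W$ on $V$. Then the ground states of $\gamma$ have no zeros.
\end{prop}

\begin{proof}
Let $(\rho,\psi)$ be a ground state. Split $\cS=S_\rho\otimes_\R\C$ into the subbundles $\cS^\pm$ on which $j=\pm i$. A non-zero covector of type $(1,0)$ annihilates $\cS^+$ and acts injectively on $\cS^-$. Write $\psi=\psi_++\psi_-$. Then $D\psi_\pm=\mu\psi_\mp$, and $\psi_-$ is the complex conjugate of $\psi_+$. Since Clifford multiplication is skew for the complex bilinear extension of the inner product, we have, pointwise,
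\begin{equation}\label{e:orth}
|\psi_+|=|\psi_-|,\qquad\langle\beta\cdot\psi_+,\psi_-\rangle=0
\quad\text{for every complex covector }\beta .
\end{equation}

Suppose that $\psi(x_0)=0$. We may assume that the collars miss $x_0$. Let $\eta$ be a meromorphic differential on $\Sigma$ whose only singularity is a double pole at $x_0$, and whose periods over $m_1,\dots,m_p$ vanish. This is the classical normalized differential of the second kind \cite{FK}. The classes of the $\alpha_l$ span the annihilator of the meridians in $H^1(\Sigma,\C)$. Therefore
\[
\eta=d\kappa+\alpha,\qquad\alpha=\sum c_l\alpha_l ,
\]
where $\kappa$ is a smooth function on $\Sigma\setminus\{x_0\}$, meromorphic near $x_0$ with a simple pole.

The $\alpha_l$ have disjoint supports, so $\alpha\wedge\bar\alpha=0$ on $V$. For every real $t$, the unitary connection
\[
d+t\begin{pmatrix}0&-\bar\alpha\\ \alpha&0\end{pmatrix}
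\]
on $V\times\C^2$ is therefore flat. Twisting $\cS$ by it gives the Dirac operator
\[
D_t(\varphi_1,\varphi_2)=(D\varphi_1-t\bar\alpha\cdot\varphi_2,\;D\varphi_2+t\alpha\cdot\varphi_1).
\]
By assumption, the Hermitian form
\[
q_t(v,w)=\int_\Sigma\bigl(\langle D_tv,D_tw\rangle-\mu^2\langle v,w\rangle\bigr)
\]
is non-negative on $L^2_1$.

Put $w_t=(\psi_+,\,t\kappa\psi_+)$. This section is bounded because $\psi(x_0)=0$. Since $\eta\cdot\psi_+=0$,
\[
D_tw_t=(\mu\psi_--t^2\kappa\,\bar\alpha\cdot\psi_+,\;t\mu\kappa\psi_-)
\]
outside $x_0$, and this is bounded too. So $w_t\in L^2_1$, and \eqref{e:orth} yields
\[
q_t(w_t,w_t)=t^4\int_\Sigma|\kappa\,\bar\alpha\cdot\psi_+|^2 .
\]
Let $v=(0,\varphi)$, where $\varphi$ is a smooth section of $\cS$ vanishing near $x_0$. The Cauchy--Schwarz inequality gives $q_t(w_t,v)=O(t^2)$. The adjoint of $-\bar\alpha\cdot$ is $\alpha\cdot$, so integration by parts gives
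\begin{align*}
q_t(w_t,v)&=t\mu\int_\Sigma\langle\alpha\cdot\psi_-+D(\kappa\psi_-)-\mu\kappa\psi_+,\varphi\rangle+O(t^3)\\
&=t\mu\int_\Sigma\langle\eta\cdot\psi_-,\varphi\rangle+O(t^3).
\end{align*}
Hence $\eta\cdot\psi_-=0$. As $\eta$ has finitely many zeros, $\psi_-=0$ and so $\psi=0$, a contradiction.
\end{proof}

\subsection{The inequality of Hijazi and Montiel}

Let $G$ be a Riemannian metric on $V$. We denote by $g$ the induced metric on $\Sigma$, by $\nu$ the inner unit normal, by $A=-\nabla\nu$ the shape operator, and by $H=\frac12\operatorname{tr}A$ the mean curvature. Thus $H=1$ for the unit ball.

The spin bundle $S_V$ of $V$ restricts to that of $(\Sigma,g)$, a tangent vector $X$ acting as $X\cdot\nu\,\cdot$. Under this identification $j$ acts as $\pm\nu\,\cdot$. Let $\Phi$ be a section of $S_V\otimes W$, with $W$ flat, and let $\varphi$ be its restriction to $\Sigma$. The Gauss formula and the Schr\"odinger--Lichnerowicz formula give \cite{HMZ}
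\begin{gather}
D\varphi=H\varphi-\nu\cdot\sum_k e_k\cdot\nabla_k\Phi,\label{e:gauss}\\
\int_\Sigma\bigl(\langle D\varphi,\varphi\rangle-H|\varphi|^2\bigr)
=\int_V\bigl(|\nabla\Phi|^2+\tfrac14\Scal|\Phi|^2-|D_V\Phi|^2\bigr).\label{e:reilly}
\end{gather}
For trivial $W$ the next result is due to Hijazi and Montiel \cite{HM}. We repeat their argument because the twisted case is needed. It applies to any compact connected spin 3-manifold with boundary $\Sigma$.

\begin{prop}\label{p:HM}
If $\Scal\ge0$ and $H>0$, then $\lambda(H^2g,W)\ge1$ for every flat Hermitian bundle $W$. Every eigenspinor of $H^2g$ with eigenvalue $1$ is $H^{-1/2}$ times the restriction of a parallel section of $S_V\otimes W$.
\end{prop}

\begin{proof}
Let subscripts $\pm$ denote the components on which $j=\pm i$; the operator $D$ interchanges them. The boundary conditions $\Phi_+=0$ and $\Phi_-=0$ for $D_V$ are elliptic and adjoint to each other \cite{BB,HM}. By \eqref{e:reilly}, a solution of $D_V\Phi=0$ satisfying either of them is parallel and vanishes on $\Sigma$, so it is zero.

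Given $\varphi_+$ on $\Sigma$, we can therefore solve $D_V\Phi=0$ with $\Phi_+=\varphi_+$. Completing the square in \eqref{e:reilly}, we find
\begin{multline*}
\int_\Sigma\bigl(H^{-1}|D\varphi_+|^2-H|\varphi_+|^2\bigr)\\
=\int_\Sigma H^{-1}|D\varphi_+-H\Phi_-|^2+\int_V\bigl(|\nabla\Phi|^2+\tfrac14\Scal|\Phi|^2\bigr)\ge0 .
\end{multline*}
The same holds with the signs exchanged. By \eqref{e:conf}, this is the stated bound for the metric $H^2g$.

An eigenspinor with eigenvalue $1$ is $H^{-1/2}\varphi$, where $D\varphi=H\varphi$. Then $D\varphi_+=H\varphi_-$ and $D\varphi_-=H\varphi_+$. Hence $\int H|\varphi_-|^2=\int H|\varphi_+|^2$, and the left-hand side above vanishes. It follows that $\Phi$ is parallel and $\Phi_-=\varphi_-$.
\end{proof}

\section{Flat fillings}\label{s:fill}

\begin{defn}
A \emph{flat filling} of a metric $\gamma$ on $\Sigma=\partial V$ is a flat metric $G$ on $V$ such that $H>0$ and $H^2g$ is a constant multiple of $\gamma$.
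\end{defn}

A flat metric has a \emph{developing map}, that is, a local isometry $F:\tV\to\R^3$. It is equivariant with respect to a homomorphism from $\Gamma$ to the Euclidean motions, the \emph{holonomy}. Note that $H^2g$ does not change when $G$ is multiplied by a constant.

\begin{prop}\label{p:filled}
Let $G$ be a flat filling of $\gamma$. Then $\mu(\gamma)>0$, $H^2g=\mu(\gamma)^2\gamma$, and $\lambda(\gamma,W)\ge\mu(\gamma)$ for every flat Hermitian bundle $W$. Every ground state $(\rho,\psi)$ is nowhere zero. Moreover, a constant multiple of $G$ has a developing map $F$ such that $dF=\xi_\psi$ on $\hS$ and the linear part of the holonomy is conjugation by $\rho$.
\end{prop}

\begin{proof}
Let $H^2g=c^2\gamma$ with $c>0$. By Proposition~\ref{p:HM}, $\lambda(\gamma,W)\ge c$ for all $W$. The parallel spinors on $\tV$ form a quaternionic line, so each non-zero one is equivariant with respect to some homomorphism $\Gamma\to\Sp(1)$. By \eqref{e:gauss} and \eqref{e:conf}, it gives an eigenspinor of $\gamma$ with eigenvalue $c$. Hence $\mu(\gamma)=c$.

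By Proposition~\ref{p:HM}, any ground state $(\rho,\psi)$ arises in this way from a parallel $\rho$-equivariant spinor $\Psi$ on $\tV$. In particular it has no zeros. The 1-form $X\mapsto(\Psi,X\cdot\Psi)$ on $\tV$ is parallel, equivariant, and a constant multiple of an isometry onto $\ImH$. Since $j=\pm\nu$, its restriction to $\hS$ is $\pm\xi_\psi$. Take for $F$ a primitive of this form, with the appropriate sign.
\end{proof}

We shall use twice an observation that goes back to Frankel \cite{Fra}. Let two surfaces be the graphs of functions $u_1$ and $u_2$ that have a critical point at the origin. Suppose that the first has positive mean curvature for the upward normal, and the second for the downward normal. Then $\Delta u_1>0>\Delta u_2$ at the origin, so
\begin{equation}\label{e:frankel}
u_2-u_1\ \text{ has no local minimum at the origin.}
\end{equation}

\begin{thm}\label{t:unique}
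A flat filling of $\gamma$ is unique up to a constant factor and a diffeomorphism of $V$ that is the identity on $\Sigma$.
\end{thm}

\begin{proof}
Let $G$ and $G'$ be two flat fillings. Apply Proposition~\ref{p:filled} to both, with the same ground state. After rescaling and translating, we obtain developing maps $F$ and $F'$ that agree on $\hS$ and have the same holonomy. The inner normals correspond, since both point in the direction of the mean curvature vector. Consider the closed $\Gamma$-invariant set
\[
Y=\{(x,x')\in\tV\times\tV\mid F(x)=F'(x')\}.
\]
Call $(x,x')\in Y$ a boundary point if $x$ or $x'$ lies in $\hS$. Away from such points $Y$ is a flat manifold, and the two projections are local isometries. Near a point of $Y_0=\{(x,x)\mid x\in\hS\}$, the set $Y$ is the graph of a local isometry that is the identity on $\hS$. Hence the set $Y_1$ of the remaining boundary points is closed.

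We claim that no rectifiable path in $Y$ joins $Y_0$ to $Y_1$. Otherwise, since $Y_0/\Gamma$ is compact, the Arzel\`a--Ascoli theorem gives a shortest one. It has no boundary points other than its ends, so it develops onto a straight segment $\sigma$ in $\R^3$. Let $P$ and $Q$ be the developed images of small pieces of $\hS$ at its beginning and at its end. For $Q$ we use a factor in which the end lies on $\hS$.

Take a segment from $P$ to $Q$ close to $\sigma$. Lift it to $Y$, starting from its midpoint and going in both directions until a boundary point is met. This happens at the latest on reaching $P$ and $Q$. The two points met are close to the ends of the shortest path, so they lie in $Y_0$ and in $Y_1$. The segment is therefore at least as long as $\sigma$. Thus $\sigma$ locally minimizes the distance from $P$ to $Q$. It is orthogonal to both, and their inner normals point towards each other. This contradicts \eqref{e:frankel} and proves the claim.

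The points that can be joined to $Y_0$ by rectifiable paths in $Y$ thus form a complete connected flat manifold with boundary $Y_0$. Its two projections to $\tV$ are local isometries that map boundary to boundary and interior to interior. They are coverings, hence diffeomorphisms. This manifold is then the graph of a $\Gamma$-equivariant isometry from $(\tV,G)$ to $(\tV,G')$ that is the identity on $\hS$.
\end{proof}

\begin{lemma}
Let $G_i$ be flat metrics on $V$ whose induced metrics $g_i$ and shape operators $A_i$ converge smoothly to a metric $g$ and to an endomorphism $A$ with positive trace. Then $V$ carries a flat metric with induced metric $g$ and shape operator $A$.
\end{lemma}

\begin{proof}
The mean curvatures $H_i$ are eventually bounded below by some $H_0>0$. Along every inner normal geodesic a focal point occurs within distance $1/H_0$. So every point of $(V,G_i)$ lies within this distance of $\Sigma$.

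Fix a small $\delta>0$ and a function $\tau:[0,\delta]\to[0,\delta]$ that equals $t$ near $0$ and vanishes near $\delta$. Attach to $V$ an outer collar $\Sigma\times[0,\delta]$ with the metric
\[
dt^2+g_i\bigl((1+\tau(t)A_i)\,\cdot\,,(1+\tau(t)A_i)\,\cdot\,\bigr).
\]
This extends $G_i$ smoothly and is a product near $t=\delta$. Doubling gives closed manifolds $(K_i,G_i)$. Their diameters, curvatures and covariant derivatives of curvature are uniformly bounded, and their volumes are bounded below. By Cheeger's estimate of the injectivity radius \cite{Ce} and the smooth compactness theorem \cite{Ha}, after passing to a subsequence there are diffeomorphisms $\Phi_i:K\to K_i$ such that $\Phi_i^*G_i$ converges smoothly to a metric $G$.

The maps $\Phi_i^{-1}$ restrict to embeddings $\iota_i:\Sigma\times[0,\delta]\to K$, which are isometric for convergent sequences of metrics. A subsequence therefore converges smoothly to an isometric immersion $\iota$. Being a limit of embeddings of the same dimension as $K$, it is injective on the open collar.

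Suppose that $\iota(x,0)=\iota(y,0)$ with $x\neq y$. Small one-sided neighbourhoods of $(x,0)$ and $(y,0)$ have images with disjoint interiors. So the two sheets of $\iota(\Sigma\times0)$ are tangent, their inner normals are opposite, and each lies on the inner side of the other. In normal coordinates this contradicts \eqref{e:frankel}. Hence $\iota$ embeds $\Sigma\times0$.

There are then diffeomorphisms $\Theta_i$ of $K$, tending to the identity, such that $\Theta_i\circ\iota=\iota_i$ on $\Sigma\times 0$. For large $i$, the map $\Phi_i\circ\Theta_i$ takes one fixed side of $\iota(\Sigma\times0)$ diffeomorphically onto $V$, and it inverts $\iota$ on the boundary. On that side $G$ is the limit of the flat metrics $(\Phi_i\circ\Theta_i)^*G_i$. So it is flat and induces $g$ and $A$. Transport it to $V$ by one of these diffeomorphisms.
\end{proof}

Let $\cM$ be the space of all metrics on $\Sigma$ with the smooth topology. Let $\cF\subset\cM$ be the set of those that have a flat filling, and put
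\[
\cU=\{\gamma\in\cM\mid\mu(\gamma)>0\}.
\]
Thus $\gamma\in\cU$ if, and only if, there is no non-zero harmonic $\rho$-spinor for any $\rho:\Gamma\to\Sp(1)$. The set $\cU$ is open by (C), and it is a union of conformal classes by \eqref{e:conf}.

\begin{thm}\label{t:main}
The set $\cF$ is a non-empty union of connected components of $\cU$. In particular, if a metric has a flat filling, then so does every metric conformal to it.
\end{thm}

\begin{proof}
Every handlebody embeds in $\R^3$ with $H>0$, as a thin neighbourhood of a graph \cite{LM}. So $\cF$ is not empty, and $\cF\subset\cU$ by Proposition~\ref{p:filled}.

\smallskip
\emph{The set $\cF$ is open.} Let $G$ be a flat filling of $\gamma$ and let $\gamma_i\to\gamma$. It suffices to fill the members of a subsequence. By (C), we may assume that ground states $(\rho_i,\psi_i)$ of $\gamma_i$ converge to a ground state $(\rho,\psi)$ of $\gamma$. Rescale $G$ and take the developing map $F$ given by Proposition~\ref{p:filled}.

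For large $i$ we have $\mu(\gamma_i)>0$, and $\psi_i$ has no zeros. Proposition~\ref{p:weier} gives immersions $f_i:\hS\to\R^3$ that are equivariant with respect to homomorphisms $\theta_i$. Normalize them to agree with $F$ at one point. Then $f_i\to F|_{\hS}$, and $\theta_i$ converges to the holonomy of $F$.We extend $f_i$ to $\tV$ as in the Ehresmann--Thurston holonomy principle. Choose a compactly supported function $\zeta$ on $\tV$ whose translates by $\Gamma$ sum to $1$, and put
\[
F_i(x)=\sum_{a\in\Gamma}\zeta(a^{-1}x)\,\theta_i(a)\,F(a^{-1}x).
\]
Then $F_i$ is $\theta_i$-equivariant and $F_i\to F$. Add to $F_i$ the difference $f_i-F_i|_{\hS}$, extended over a fixed invariant collar and multiplied by a fixed cut-off function. The resulting maps are $\theta_i$-equivariant, equal $f_i$ on $\hS$, and still converge to $F$ smoothly on compact sets. For large $i$ they are local diffeomorphisms, and they induce flat metrics $G_i\to G$ on $V$. These have $H_i>0$. By Proposition~\ref{p:weier}, they fill $\gamma_i$.

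\smallskip
\emph{The set $\cF$ is closed in $\cU$.} Let $G_i$ be flat fillings of $\gamma_i$, and let $\gamma_i\to\gamma\in\cU$. By Proposition~\ref{p:filled}, $\lambda(\gamma_i,W)\ge\mu(\gamma_i)$ for every $W$. By (C), $\lambda(\gamma,W)\ge\mu(\gamma)>0$, and we may assume that ground states $\psi_i$ of $\gamma_i$ converge to a ground state $\psi$ of $\gamma$. By Proposition~\ref{p:nozero}, $\psi$ has no zeros. So a primitive $f$ of $\xi_\psi$ is an immersion with non-vanishing mean curvature, and $H^2g=\mu(\gamma)^2\gamma$.

Rescale $G_i$ so that its developing map restricts on $\hS$ to a primitive of $\xi_{\psi_i}$. The induced metrics and the shape operators of the $G_i$ then converge to those of $f$, the normal being chosen so that $H>0$. The Lemma provides a flat filling of $\gamma$.

\smallskip
The last assertion follows because conformal classes are connected.
\end{proof}

\section{Topological conditions}\label{s:top}

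\noindent It remains to see how the set $\cU$ depends on the genus.

\begin{thm}\label{t:low}
If $V$ is a ball or a solid torus, then every metric on $\partial V$ has a flat filling. The filling is unique up to a constant factor and a diffeomorphism that is the identity on $\partial V$.
\end{thm}

\begin{proof}
The space $\cM$ is connected. By Theorems~\ref{t:unique} and~\ref{t:main}, it is enough to show that $\cU=\cM$. On the sphere there are no harmonic spinors. On the torus we may take $\gamma$ flat, and then every harmonic section of $S\otimes E_\rho$ is parallel. The holonomy of $S$ along a meridian is $-1$, because the spin structure extends over the disc bounded by it. The holonomy of $E_\rho$ along the meridian is trivial. So there is no non-zero parallel section.
\end{proof}

For the ball, the developing map is an immersion of $V$ itself, and $\mu(\gamma)=\lambda_1(\gamma)$. Immersions of the sphere that extend to immersions of the ball are called \emph{Alexandrov embedded}. We take their mean curvature with respect to the inner normal.

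\begin{cor}
{\rm(i)} For every metric $\gamma$ on $S^2$ there is an Alexandrov embedded immersion $f:S^2\to\R^3$ with $H>0$ and $H^2g=\lambda_1(\gamma)^2\gamma$. It is unique up to similarities of $\R^3$.

\noindent{\rm(ii)} An immersed sphere with positive mean curvature is Alexandrov embedded if, and only if, $\lambda_1(H^2g)=1$.

\noindent{\rm(iii)} The space of Alexandrov embedded immersions of $S^2$ with $H>0$, modulo similarities, is contractible.

\noindent{\rm(iv)} For every metric $\gamma$ on $S^2$, the number $\lambda_1(\gamma)$ is the largest $c$ for which there is a compact orientable Riemannian 3-manifold with $\Scal\ge0$ and boundary $S^2$, on which $H>0$ and $H^2g=c^2\gamma$.
\end{cor}

\begin{proof}
Part (i) is Theorem~\ref{t:low} combined with Proposition~\ref{p:filled}.

In (ii), necessity follows from Proposition~\ref{p:filled}. Conversely, by \eqref{e:gauss}, a constant spinor on $\R^3$ gives an eigenspinor $\psi$ of $H^2g$ with eigenvalue $1$, and $\xi_\psi$ is $df$ up to a similarity. If $\lambda_1(H^2g)=1$, then $\psi$ is a ground state. By Theorem~\ref{t:low} and Proposition~\ref{p:filled}, $f$ is then the boundary value of a developing map.

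By (i), the map $f\mapsto H^2g$ is a continuous bijection from the space in (iii) onto the space of metrics modulo constant factors. Its inverse is continuous by (C). The latter space is contractible.

In (iv), the upper bound is Proposition~\ref{p:HM}, since orientable 3-manifolds are spin. It is attained by the flat ball of (i).
\end{proof}

\begin{exmp}
The sphere in (i) need not be embedded. A long thin tube with rounded ends that passes through itself has $H>0$, and it is the only solution for its own metric $H^2g$. In general,
\[
\lambda_1(\gamma)^2\operatorname{area}(\gamma)=\int_{S^2}H^2\,dA_g .
\]
Thus B\"ar's inequality $\lambda_1^2\operatorname{area}\ge4\pi$ \cite{Ba} becomes Willmore's inequality for this sphere. By the theorem of Li and Yau \cite{LY}, the sphere is embedded whenever $\lambda_1^2\operatorname{area}<8\pi$.
\end{exmp}

\begin{exmp}
A flat metric on the boundary of a solid torus is filled by the quotient of a round solid cylinder by a screw motion. The translation length and the angle are determined by the conformal class. For an arbitrary metric, Theorem~\ref{t:low} gives a solid cylinder immersed in $\R^3$, with $H>0$, that is invariant under one Euclidean motion. The rotation angle of this motion is found by minimizing the first Dirac eigenvalue over the flat connections on the solid torus.
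\end{exmp}

\begin{exmp}
Let $p\ge3$. B\"ar and Schmutz \cite{BS} showed that every bounding spin structure on a surface of genus $p$ has harmonic spinors for some conformal structure. For such a structure $\mu(\gamma)=0$, and no metric in the conformal class has a flat filling. So $\cF\neq\cM$, and the condition $\mu>0$ in Theorem~\ref{t:main} cannot be dropped. For $p\ge2$ we have not determined which components of $\cU$ belong to $\cF$; in particular, we do not know whether $\cF=\cU$.
\end{exmp}

\end{document}
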